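# Approximating Windy and Mixed Postman Tours Below 3/2

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the *windy postman problem*: given a connected graph in which the cost of traversing an edge depends on the direction, find a cheapest closed walk that traverses every edge. Its best-known special case is the *mixed postman problem*, in which each edge is either one-way or has the same cost in both directions. In 1999, Raghavachari and Veerasamy obtained an approximation guarantee of $\frac32$ for both problems, and we know of no later improvement for either one.

We give a deterministic algorithm with guarantee $\frac{61}{41}+\varepsilon$ for every $\varepsilon>0$, where $\frac{61}{41}<1.488$. The guarantee is relative to the LP relaxation with odd-cut constraints, so the integrality ratio of that relaxation is at most $\frac{61}{41}$.

Our method has analogues of the best-of-many rounding and the correction vectors that Cheriyan, Friggstad, and Gao used for connected $T$-joins. Here the correction vector is a flow modulo 2. We construct it with the orientation technique that Thomassen, and Lovász, Thomassen, Wu, and Zhang, developed for the weak 3-flow conjecture.

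## 1 Introduction

Let $G=(V,E)$ be a connected graph, possibly with parallel edges. Each edge can be traversed in two directions, and each direction has a cost that is a nonnegative rational or $\infty$. A *postman tour* is a closed walk that traverses every edge at least once, in either direction. The *windy postman problem*, introduced by Minieka [11], asks for a postman tour of minimum cost. We assume that a tour of finite cost exists. We also assume that $G$ has no loops, since a loop is simply traversed once in its cheaper direction. In the *mixed postman problem*, every edge has either two equal costs or one infinite cost.

Edmonds and Johnson [3] solved the purely undirected and the purely directed cases in polynomial time. Papadimitriou [14] showed that the mixed case is NP-hard. Frederickson [4] gave a $\frac53$-approximation for the mixed case. Win [19] solved the windy problem on graphs with even degrees, and gave a 2-approximation in general. Raghavachari and Veerasamy then reached $\frac32$ for the mixed problem [15] and for the windy problem [16]. To our knowledge, $\frac32$ has remained the best guarantee for both.

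Recently, Li et al. [8] passed $\frac32$ for the undirected *rural* postman problem. There the difficulty is to connect the required edges. In our problem connectivity is automatic, and the difficulty is to reconcile parity with direction.

Our approach loosely resembles the plan that An, Kleinberg, and Shmoys [1] introduced for the $s,t$ path TSP, and that Cheriyan, Friggstad, and Gao [2] extended to connected $T$-joins. One solves an LP relaxation, writes its solution as an average of integral objects, repairs each object, and returns the best result. The cost of the repair is bounded by a fractional solution with three ingredients: a multiple of the sampled object, a multiple of the LP solution, and a correction vector. In our setting the sampled objects are circulations rather than spanning trees.

Section 3 derives the guarantee of $\frac32$ in this setting. Section 4 improves it to $\frac{61}{41}+\varepsilon$, for the windy problem and hence for the mixed problem.

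### 1.1 New Contributions on Postman Tours

A tour is described by its net flow on each edge. An edge with net flow zero has to be traversed twice, so we want odd net flow on such edges. Let $f$ be the net flow of the LP solution.

There are two natural ways to round $f$. The first rounds it to an integral circulation and ignores parity. The second fixes the parities with a $T$-join, where $T$ is the set of nodes of odd degree. A one-way edge in the join then needs flow at least 2, and we provide this by replacing $f$ with $2f$. The average of the two methods gives $\frac32$.

The second method is wasteful, since it doubles the flow on every edge although few edges may be in the join. We instead sample an integral circulation $h$, with mean about $\frac32 f$, that chooses the parities and also supplies extra flow where it is needed. On a one-way edge with $f_e$ close to 1, we ensure $h_e\ge1$, so that $h_e\geq 2$ whenever $h_e$ is even. We then round
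$$\tfrac1{10}\,h+\tfrac95\,f$$
to a circulation with the parities of $h$. The mean of this vector is about $\frac{39}{20}f$, instead of $2f$.

To sample $h$ we need a correction vector. This is a real flow, small on each edge, whose net outflow is an odd integer at the nodes of $T$ and an even integer elsewhere. In [2] the correction vectors come from the max-flow/min-cut theorem. Ours has to satisfy a congruence, and we obtain it from an orientation theorem of Lovász, Thomassen, Wu, and Zhang [10], which builds on work of Thomassen [17]. Their theorem requires high edge-connectivity, whereas our LP controls only the $T$-odd cuts. We remove the remaining narrow cuts one at a time.

The orientation theorem is not ours. Appendix A reproduces its proof, because we need it for an even parameter and in algorithmic form.

## 2 Preliminaries

We write $\xi^+=\max\{\xi,0\}$ for a real number $\xi$. For $S\subseteq V$, let $\delta(S)$ be the set of edges with exactly one end in $S$. Let $T$ be the set of nodes of odd degree in $G$. A set $S$, or its cut, is *$T$-odd* if $|S\cap T|$ is odd, and *$T$-even* otherwise. Thus $S$ is $T$-odd exactly when $|\delta(S)|$ is odd. A *$T$-join* is a set of edges whose odd-degree nodes are exactly $T$.

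Give each edge a reference direction, called *forward*. For $z\in\mathbb R^E$, let $\partial z(v)$ be the sum of $z$ over the edges leaving $v$ minus the sum over the edges entering $v$. We call $z$ a *circulation* if $\partial z=0$; its entries may be negative. For the all-ones vector $\mathbf 1$, the integer $\partial\mathbf 1(v)$ is odd exactly when $v\in T$.

An integral circulation $g$ defines a postman tour. Traverse $e$ forward $g_e$ times if $g_e>0$, backward $-g_e$ times if $g_e<0$, and once in each direction if $g_e=0$. These traversals are balanced at every node and cover a connected graph, so they form a closed walk. Define the *loss* of an integer $n$ by
$$
\ell(n)=\begin{cases}0& n\ge1,\\ 2& n=0,\\ -2n& n\le-1.\end{cases}
$$
The tour traverses $e$ backward $\ell(g_e)/2$ times and forward $g_e+\ell(g_e)/2$ times.

We represent tours by these counts. To obtain a walk of polynomial length and no greater cost, decompose the counts into directed cycles and keep at most $|E|$ cycles that cover all edges.

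All of our rounding steps use the following standard consequence of total unimodularity. It underlies Tutte's lifting of modular flows [18] and Win's result on graphs with even degrees [19].

**Lemma 2.1.** *Let $q\in\{1,2\}$. Let $t\in\mathbb Q^E$ satisfy $\partial t(v)\in q\mathbb Z$ for all $v$, and let $\mu$ be a rational circulation. Let $m_e$ be the largest element of $t_e+q\mathbb Z$ that is at most $\mu_e$. In polynomial time we can list a distribution on at most $|E|+1$ circulations $g$ such that $\mathbf E[g]=\mu$ and $g_e\in\{m_e,m_e+q\}$ for all $e$.*

**Proof.** The vector $z=(\mu-m)/q$ lies in $[0,1]^E$, and $\partial z=-\partial m/q$ is integral. Hence the polytope $\{z'\in[0,1]^E:\partial z'=\partial z\}$ is integral. Write $z$ as a convex combination of at most $|E|+1$ of its vertices $z'$, and take $g=m+qz'$. ∎

We denote a sample from this distribution by $\mathrm{Round}(\mu,t,q)$. For an integer $n$, let $\pi(n)=1$ if $n$ is odd and $\pi(n)=2$ if $n$ is even.

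**Lemma 2.2.** *Suppose that $t$ is integral and $g=\mathrm{Round}(\mu,t,2)$. If $\mu_e\ge-1$, then $\mathbf E[\ell(g_e)]=(\pi(t_e)-\mu_e)^+$.*

**Proof.** We have $g_e\ge-2$, and $\ell(n)=(\pi(n)-n)^+$ for every integer $n\ge-2$. The function $\xi\mapsto(\pi(t_e)-\xi)^+$ is linear between consecutive elements of $t_e+2\mathbb Z$. Now take expectations. ∎

### 2.1 An LP Relaxation

Let $c_e^+,c_e^-$ be the forward and backward costs of $e$, and let $x_e^+,x_e^-$ count the corresponding traversals. Variables of infinite cost are fixed to zero and omitted from the objective. We use the following known relaxation; see Grötschel and Win [7].

$$
\begin{array}{lrcll}
\textbf{(L.P.1)}\quad\text{minimize:}&\sum_e (c_e^+x_e^++c_e^-x_e^-)\\
\text{subject to:}&\partial(x^+-x^-)&=&0\\
&x_e^++x_e^-&\ge&1&\forall e\in E\\
&\sum_{e\in\delta(S)}(x_e^++x_e^--1)&\ge&1&\forall\ T\text{-odd } S\\
&x^+,\,x^-&\ge&0
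\end{array}
$$

The cut constraints are valid because a closed walk crosses every cut an even number of times. They can be separated by computing a minimum $T$-odd cut [13], so the LP can be solved in polynomial time [6].

Fix an optimal solution, of value $OPT_{LP}$. Choose the reference directions so that $x_e^+\ge x_e^-$ for all $e$, and define
$$
f_e=x_e^+-x_e^-,\qquad p_e=x_e^++x_e^--1,\qquad a_e=(1-f_e)^+,\qquad u_e=2x_e^--a_e .
$$
Then $f$ is a nonnegative circulation. The vector $p$ is nonnegative and satisfies $p(\delta(S))\ge1$ for every $T$-odd $S$. Moreover,
$$
u_e=p_e\ \text{ if } f_e\le1,\qquad u_e=p_e-(f_e-1)=2x_e^-\ \text{ if } f_e\ge1. \tag{1}
$$
In particular, $u\ge0$.

**Lemma 2.3.** *Suppose that a random integral circulation $g$ satisfies*
$$\mathbf E[g_e]\le\alpha f_e\quad\text{and}\quad \mathbf E[\ell(g_e)]\le\alpha(a_e+u_e)\qquad\text{for all } e .$$
*Then the expected cost of its tour is at most $\alpha\cdot OPT_{LP}$.*

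**Proof.** Since $a_e+u_e=2x_e^-$, the expected number of backward traversals of $e$ is at most $\alpha x_e^-$. The expected number of forward traversals is at most $\alpha f_e+\alpha x_e^-=\alpha x_e^+$. In particular, a direction of infinite cost is used with probability zero. ∎

## 3 A 3/2-Approximation Algorithm

This section recovers the guarantee of Raghavachari and Veerasamy, who also combine two complementary algorithms. We need both of the procedures below in Section 4.

**Procedure A.** Return $g=\mathrm{Round}(f,0,1)$.

Here $g_e\ge0$, and $g_e=0$ with probability $a_e$. Hence
$$\mathbf E[g_e]=f_e,\qquad \mathbf E[\ell(g_e)]=2a_e. \tag{2}$$

For the second procedure we use the theorem of Edmonds and Johnson [3]: a nonnegative vector with value at least 1 on every $T$-odd cut dominates a convex combination of $T$-joins. Such a combination can be computed in polynomial time [6].

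**Procedure B.** Sample a $T$-join $J$ with $\Pr[e\in J]\le p_e$ for all $e$. Return $g=\mathrm{Round}(2f,\mathbf 1+\chi(J),2)$, where $\chi(J)$ is the incidence vector of $J$.

The vector $\partial(\mathbf 1+\chi(J))$ is even at every node, so Lemma 2.1 applies. By Lemma 2.2, the loss is zero if $f_e\ge1$. If $f_e\le1$, its expectation is at most $(1-2f_e)^++p_e$. Using (1), we get
$$\mathbf E[g_e]=2f_e,\qquad \mathbf E[\ell(g_e)]\le a_e+u_e. \tag{3}$$

**Theorem 3.1** (cf. [15, 16]). *The cheapest tour that Procedure A or Procedure B can return costs at most $\frac32\, OPT_{LP}$.*

**Proof.** Run each procedure with probability $\frac12$. Then $\mathbf E[g_e]=\frac32f_e$ and $\mathbf E[\ell(g_e)]\le\frac32a_e+\frac12u_e$. Apply Lemma 2.3. ∎

The coefficient of $u_e$ in this proof is only $\frac12$. We will spend this slack to reduce the other two coefficients.

## 4 An Improved Approximation

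**Theorem 4.1.** *For every rational $\varepsilon\in(0,\frac1{100}]$, a deterministic algorithm finds a postman tour of cost at most $(\frac{61}{41}+\varepsilon)\,OPT_{LP}$. Its running time is polynomial in the input size and $1/\varepsilon$.*

Taking $\varepsilon=1/5000$ gives a guarantee below $1.488$. Letting $\varepsilon\to0$ shows that the integrality ratio of (L.P.1) is at most $\frac{61}{41}$.

### 4.1 The Algorithm

The correction vector is given by the next lemma, which we prove in Section 4.4.

**Lemma 4.2.** *In time polynomial in the input size and $1/\varepsilon$, we can find $s\in\mathbb Q^E$ such that*

1. *$|s_e|\le3p_e+\varepsilon$ for every edge $e$, and*
2. *$\partial s(v)$ is an odd integer for $v\in T$, and an even integer for $v\notin T$.*

Set
$$\kappa=\tfrac3{10}+\varepsilon,\qquad \nu=\tfrac32+2\varepsilon,\qquad t=\mathbf 1+s+\kappa f .$$
Since $f$ is a circulation, $\partial t(v)$ is an even integer at every node. The term $\kappa f$ is there to keep $t_e\geq 1$ on one-way edges with small $p_e$, even when $s_e$ is negative.

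**Procedure C.**

1. Let $y=\mathrm{Round}(\nu f,t,2)$. This circulation may be fractional.
2. Let $h=\mathrm{Round}(y,0,1)$. This circulation is integral.
3. Let $\mu=\frac1{10}h+\frac95f$, and return $g=\mathrm{Round}(\mu,h,2)$.

Our algorithm lists all possible outcomes of Procedures A, B, and C, and returns the cheapest of the corresponding tours. Procedure C has at most $(|E|+1)^3$ outcomes, so the list has polynomial size.

### 4.2 Bounding the Loss

Each rounding step preserves the mean. Thus Procedure C satisfies
$$\mathbf E[g_e]=\Big(\tfrac{\nu}{10}+\tfrac95\Big)f_e=\Big(\tfrac{39}{20}+\tfrac\varepsilon5\Big)f_e. \tag{4}$$

**Lemma 4.3.** *Procedure C satisfies $\mathbf E[\ell(g_e)]\le(1+\varepsilon)a_e+3u_e$ for every edge $e$.*

**Proof.** Fix $e$ and drop it from the notation. We begin with three observations.

First, $y>\nu f-2\ge-2$, so $h\ge-2$ and $\mu\ge-\frac15$. Writing $\pi=\pi(h)$, Lemma 2.2 gives
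$$\mathbf E[\ell(g)]=\mathbf E[(\pi-\mu)^+]. \tag{5}$$

Second, given $y$, the probability that $h$ is even equals the distance from $y$ to the nearest odd integer. Since $y\in t+2\mathbb Z$, this is also the distance from $t$ to the nearest odd integer. Therefore
$$P:=\Pr[h\text{ is even}]\le|t-1|\le3p+\kappa f+\varepsilon, \tag{6}$$
and $\mathbf E[\pi]=1+P$.

Third, we claim that
$$\Pr[h\le0]\le\tfrac12(t-\nu f)^++(1-t)^+. \tag{7}$$
If $t\le\nu f$, then $y\ge t$ always. If $\nu f<t<\nu f+2$, then $y\in\{t-2,t\}$, and $y=t-2$ has probability $\frac12(t-\nu f)$. If $t\ge\nu f+2$, the first term of (7) is at least 1. So in all cases $\Pr[y<t]\le\frac12(t-\nu f)^+$. Given a value $y\ge t$, the probability of $h\le0$ is at most $(1-y)^+\le(1-t)^+$. This proves (7).

*Case 1: $f\le\frac23$.* Here $a=1-f$ and $u=p$. By convexity,
$$(\pi-\mu)^+\le\tfrac9{10}(\pi-2f)^++\tfrac1{10}(\pi-h)^+ .$$
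Clearly $\mathbf E[(\pi-2f)^+]\le(1-2f)^++P$.

We also have $\mathbf E[(\pi-h)^+]\le1+P$. To see this, recall that $y\in\{m,m+2\}$, with $m$ as in Lemma 2.1. If $m\ge0$, then $h\ge0$, so $(\pi-h)^+\le\pi$. If $m<0$, then $h\le2$, so $\pi-h\ge0$ and the expectation equals $1+P-\nu f$.

Combining these bounds with (5) and (6),
$$\mathbf E[\ell(g)]\le\tfrac9{10}(1-2f)^++\tfrac1{10}+\kappa f+\varepsilon+3u .$$
If $f\le\frac12$, the right-hand side equals $1+\varepsilon-(\frac32-\varepsilon)f+3u$, which is at most $(1+\varepsilon)a+3u$. If $\frac12\le f\le\frac23$, it is at most $\frac3{10}+2\varepsilon+3u$. This is at most $a+3u$, because $a\ge\frac13$.

*Case 2: $f\ge\frac23$.* Now $\nu f\ge1$, so $y>-1$ and $h\ge-1$. We evaluate $(\pi-\mu)^+$ for each value of $h$.

- If $h$ is odd, then $\mu\ge\frac65-\frac1{10}>1$, and the value is 0.
- If $h$ is even and $h\ge2$, the value is at most $(\frac95-\frac95f)^+=\frac95a$.
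- If $h=0$, the value is $(2-\frac95f)^+\le\frac95a+\frac15$.

For $f\ge\frac{10}9$, the value is zero in all three cases. So assume $f\le\frac{10}9$. By (5),
$$\mathbf E[\ell(g)]\le\tfrac95aP+\tfrac15\Pr[h=0]. \tag{8}$$
From $|s|\le3p+\varepsilon$ we obtain
$$1-t\le3p+\varepsilon-(\tfrac3{10}+\varepsilon)f,\qquad t-\nu f\le1+3p+\varepsilon-(\tfrac65+\varepsilon)f .$$
We claim that
$$1-t\le3u,\qquad t-\nu f\le a+3u .$$
For $f\le1$, this follows from $p=u$, $a=1-f$, and $\varepsilon\le f/5$. For $f\ge1$, substitute $p=f-1+u$ and use $\varepsilon\le\varepsilon f$. The two upper bounds then become at most $3u+3(\frac9{10}f-1)$ and $3u+2(\frac9{10}f-1)$, respectively. Both are at most $3u$, which proves the claim.

Now (7) gives $\Pr[h=0]\le\frac12(a+9u)$. If $a>0$, then $f<1$ and $p=u$, so (6) gives $P\le3u+\frac3{10}+2\varepsilon$. Since $a\le\frac13$, it follows that $\frac95aP\le\frac95u+\frac35a$. This inequality is trivial when $a=0$. Substituting into (8),
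$$\mathbf E[\ell(g)]\le\tfrac7{10}a+\tfrac{27}{10}u\le a+3u. \qquad ∎$$

**Proof of Theorem 4.1.** For the analysis, run Procedures A, B, and C with probabilities $\frac{20}{41}$, $\frac1{41}$, and $\frac{20}{41}$. By (2), (3), and (4),
$$\mathbf E[g_e]=\frac{20+2+39+4\varepsilon}{41}\,f_e=\frac{61+4\varepsilon}{41}\,f_e .$$
By (2), (3), and Lemma 4.3,
$$\mathbf E[\ell(g_e)]\le\frac{40+1+20(1+\varepsilon)}{41}\,a_e+\frac{1+60}{41}\,u_e\le\frac{61+20\varepsilon}{41}\,(a_e+u_e).$$
Lemma 2.3 bounds the expected cost by $(\frac{61}{41}+\varepsilon)\,OPT_{LP}$. The cheapest listed tour costs no more than this expectation. ∎

### 4.3 An Example for the Correction Vector

A smaller factor than 3 in Lemma 4.2 would improve our guarantee. The following example shows that, as $\varepsilon\to0$, no factor below 2 is possible.

Take the complete graph on an even number $n$ of nodes, so that $T=V$, and let $p_e=\frac1{n-1}$ for all $e$. Suppose that $|s_e|\le Cp_e$ for all $e$ and that every $\partial s(v)$ is an odd integer. After negating $s$ if necessary, the set $S=\{v:\partial s(v)>0\}$ has at least $n/2$ nodes. Then
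$$|S|\le\sum_{v\in S}\partial s(v)\le\frac{C\,|S|\,(n-|S|)}{n-1}\le\frac{C\,|S|\,n}{2(n-1)} .$$
Hence $C\ge2-\frac2n$.

### 4.4 The Correction Vector

It remains to prove Lemma 4.2. We work with an auxiliary multigraph $H$, and write $d(A)$ for the number of its edges with exactly one end in $A$. Loops created by contractions or other operations are discarded, since their orientation does not matter.

Fix an integer $k\ge2$. A *target* is a map $b:V(H)\to\mathbb Z_{2k}$ whose values sum to zero and that satisfies $b(v)\equiv d(v)\pmod 2$ for every $v$. An orientation *meets* $b$ at $v$ if the outdegree of $v$ minus its indegree is $b(v)$ modulo $2k$. For $\beta\in\mathbb Z_{2k}$, let $\|\beta\|\in\{0,\dots,k\}$ be the least absolute value of a representative of $\beta$. Put
$$b(A)=\sum_{v\in A}b(v),\qquad \rho(A)=2k-2+\|b(A)\| .$$

The next lemma is the extension theorem of [10] in our notation. It is proved in Appendix A.

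**Lemma 4.4.** *Let $b$ be a target, let $r$ be a node of $H$, and let $W=V(H)-r$. Suppose that the edges at $r$ are already oriented so as to meet $b$ at $r$, and that*

*(a) $d(r)\le\rho(r)$, and*

*(b) $d(A)\ge\rho(A)$ for every nonempty $A\subsetneq W$, with the possible exception of one singleton $\{v_0\}$ with $b(v_0)=0$.*

*Then the orientation extends to one that meets $b$ at every node. An extension can be found in time polynomial in $k$ and the size of $H$.*

We need a version in which only the $T$-odd cuts are assumed to be large. A result of this kind for odd edge-connectivity also appears in [10].

We use Lovász's splitting theorem [9]. It states that if all degrees of a multigraph are even, then the edges at any node $v$ can be paired so that replacing each pair $xv,vx'$ by an edge $xx'$ preserves the local edge-connectivity between every two nodes other than $v$. Such a pairing can be found one pair at a time by maximum-flow computations.

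**Lemma 4.5.** *Let $k\geq 2$ be even, and let all degrees of $H$ be even. Let $T\subseteq V(H)$ have even size, and suppose that $d(A)\ge3k$ for every $T$-odd set $A$. Let $b$ equal $k$ on $T$ and $0$ elsewhere. Then an orientation that meets $b$ at every node can be found in time polynomial in $k$ and the size of $H$.*

**Proof.** Note that $b$ is a target. We use induction on the number of nodes. Call a nonempty proper subset $A$ of $V(H)$ *narrow* if $d(A)\le2k-2$. Every narrow set is $T$-even.

Every nonempty proper subset $A$ that is not narrow satisfies $d(A)\ge\rho(A)$. Indeed, $\rho(A)=2k-2$ if $A$ is $T$-even, and $\rho(A)=3k-2$ if $A$ is $T$-odd. So if there is no narrow set, we add an isolated node $r$ with $b(r)=0$ and apply Lemma 4.4.

Otherwise, find an inclusion-wise minimal narrow set $A$ by minimum-cut computations. Contract $A$ to a node $v_A$, and let $T'=T\setminus A$. In $H/A$ all degrees are even, and every $T'$-odd cut has at least $3k$ edges. Apply the splitting theorem at $v_A$, and call the resulting multigraph $H'$.

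We claim that every $T'$-odd cut of $H'$ has at least $3k$ edges. Partition the nodes of $H/A$ into classes, where two nodes are in the same class if their local edge-connectivity is at least $3k$. The node $v_A$ forms a class by itself. The classes are the components obtained from a Gomory–Hu tree [5] by deleting its edges of weight less than $3k$. Each deleted edge defines a $T'$-even cut, so every class is $T'$-even. Hence a $T'$-odd cut of $H'$ separates two nodes of some class. Splitting preserved their connectivity, which proves the claim.

By induction, $H'$ has an orientation that meets $b$. Undo the splitting, replacing each new edge by a directed path through $v_A$. This orients all edges of $H$ that are not inside $A$. The orientation meets $b$ outside $A$, and equally many edges enter and leave $A$.

Finally, contract $V(H)\setminus A$ to a node $r$ with $b(r)=0$. Condition (a) of Lemma 4.4 holds because $A$ is narrow. Condition (b) holds because no proper subset of $A$ is narrow. The lemma orients the edges inside $A$ and completes the construction. ∎

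**Proof of Lemma 4.2.** Let $k$ be the smallest even integer with $k\ge2/\varepsilon$. Form $H$ by replacing each edge $e$ of $G$ with
$$n_e=2\Big\lceil\tfrac{3k}2\min\{p_e,1\}\Big\rceil$$
parallel copies. All degrees of $H$ are even, and $H$ has $O(k|E|)$ edges. Since $p(\delta(S))\ge1$ for every $T$-odd $S$, every $T$-odd cut of $H$ has at least $3k$ edges.

Take the orientation given by Lemma 4.5. Let $ks_e$ be the number of forward copies of $e$ minus the number of backward copies. Then $|s_e|\le n_e/k\le3p_e+2/k\le3p_e+\varepsilon$. Also, $k\,\partial s(v)$ is congruent modulo $2k$ to $k$ for $v\in T$, and to $0$ for $v\notin T$. These are the two required properties. ∎

## 5 Conclusions

We obtained a deterministic $(\frac{61}{41}+\varepsilon)$-approximation algorithm for the windy postman problem, and therefore for the mixed postman problem. The analysis bounds the use of each direction of each edge separately, in terms of its value in (L.P.1).

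We do not claim that $\frac{61}{41}$ is tight, and the exact integrality ratio of (L.P.1) remains open. A more specific question is the best factor in Lemma 4.2, which lies between 2 and 3.

## Appendix A: Extending an Orientation

We prove Lemma 4.4. The reductions are those of Lovász, Thomassen, Wu, and Zhang [10], arranged as an algorithm.

If $|W|\le1$, every edge is already oriented, and the target is met because its values sum to zero. So assume $|W|\ge2$. Call $A$ *nontrivial* if $A\subsetneq W$ and $|A|\ge2$. We apply the first of the following rules that is applicable. Each rule produces instances that satisfy (a) and (b), and their solutions give a solution of the current instance.

**Rule 1: some nontrivial $A$ has $d(A)=\rho(A)$.**

Contract $A$ to a node with target $b(A)$. This preserves (a) and (b). Solving the contracted instance orients all edges that are not inside $A$.

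Next, contract the complement of $A$ to a new root, with target $-b(A)$ and with its edges oriented as just found. Condition (a) holds because $d(A)=\rho(A)$, and (b) is inherited. Solving this instance orients the remaining edges.

We always have $d(A)\equiv\rho(A)\pmod2$. So when Rule 1 does not apply,
$$d(A)\ge\rho(A)+2\qquad\text{for every nontrivial }A. \tag{9}$$

**Rule 2: some $v\in W$ has $b(v)=0$.** If (b) has an exception, take $v=v_0$.

Suppose first that $v$ has distinct neighbours $x$ and $x'$. Replace edges $xv$ and $vx'$ by an edge $xx'$. If one of the two edges was incident to $r$, the new edge inherits its direction at $r$. The degree of every node other than $v$ is unchanged, and each cut loses at most two edges. By (9), the conditions hold with $v$ as the only possible exception. In a solution, replace the new edge by a directed path through $v$.

Suppose instead that $v$ has at most one neighbour. This neighbour is not $r$, for otherwise
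$$d(W-v)=d(r)-d(v)<\rho(r)=\rho(W-v),$$
contrary to (b). Since $d(v)$ is even, we can orient half of its edges in each direction and delete $v$. The result is the same as contracting $v$ into its neighbour, or into any other node of $W$ if $v$ is isolated. Hence (a) and (b) are preserved.

From now on $b(v)\ne0$ for all $v\in W$, so (b) has no exception. Call $v$ *positive* if $b(v)\in\{1,\dots,k\}$, and *negative* if $b(v)\in\{-k,\dots,-1\}$. A node with $b(v)=k$ is both.

**Rule 3: some edge inside $W$ joins a positive node $x$ to a negative node $x'$.**

Orient the edge from $x$ to $x'$ and delete it. Subtract 1 from $b(x)$ and add 1 to $b(x')$. At each of these two nodes, both $d$ and $\rho$ drop by 1. For a nontrivial set, $d-\rho$ drops by at most 2, which (9) allows. The root is unaffected.

Before stating the remaining rules, we note that $H[W]$ is connected. Indeed, if $W$ split into nonempty sets $A,A'$ with no edge between them, then
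$$d(r)=d(A)+d(A')\ge\rho(A)+\rho(A')\ge\rho(r)+2k-2,$$
contrary to (a). So if Rule 3 does not apply, all nodes of $W$ have the same sign and none has target $k$. Reversing all directions and negating $b$ if necessary, we may assume
$$b(v)\in\{1,\dots,k-1\}\qquad\text{for all }v\in W .$$

**Rule 4: some edge is oriented from a node $x$ to $r$.**

Delete it, subtract 1 from $b(x)$, and add 1 to $b(r)$. Both $d(x)$ and $\rho(x)$ drop by 1. At the root, $d(r)$ drops by 1 and $\rho(r)$ drops by at most 1. Nontrivial sets are covered by (9).

**Rule 5: every edge at $r$ leaves $r$.**

Let $D=d(r)$, so that $b(r)\equiv D\pmod{2k}$. Condition (a) gives $D\le3k-2$. It also excludes $D=2k+j$ with $0\le j\le k-2$, since then $\rho(r)=D-2$. Thus $D<2k$.

If $D>0$, replace one edge from $r$ to a node $x$ by $k-1$ edges from $x$ to $r$. If $D=0$, choose any $x\in W$ and add $k$ edges from $x$ to $r$. In both cases, add $k$ to $b(x)$ and to $b(r)$. The contribution of the root edges at each of these two nodes has changed by $k$ modulo $2k$. Hence the old and new instances are solved by the same orientations of $H[W]$. We check the conditions.

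- The new value of $\rho(r)$ is $2k-2+|D-k|$. This is at least the new degree of $r$, which is $D+k-2$ if $D>0$ and $k$ if $D=0$.
- By (9), a nontrivial set containing $x$ now has at least $2k+(k-2)=3k-2$ edges in its cut. No value of $\rho$ exceeds this.
- The node $x$ now has degree at least $(2k-1)+(k-2)=3k-3$. Its new target has norm at most $k-1$, so $\rho(x)\le3k-3$.
- Subsets of $W$ that do not contain $x$ are unaffected.

After this rule, $x$ is negative and has a positive neighbour in $W$. So the next rule applied is Rule 1 or Rule 3.

**Running time.** Let $\Psi=|W|-1+|E(H[W])|$. Rule 1 divides $\Psi$ into two positive parts, Rules 2 and 3 decrease it, and Rules 4 and 5 leave it unchanged. Between applications of Rules 1–3, Rule 4 is used at most $3k$ times and Rule 5 at most once. So there are $O(k(\Psi+1))$ steps in total.

It remains to find a set $A$ for Rule 1, if one exists. Guess a node of $W\setminus A$ and contract it into $r$, choosing $v_0$ if there is an exception and $v_0\notin A$. If $v_0\in A$, also guess another node of $A$ and contract it with $v_0$. There are $O(|W|^2)$ guesses.

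By (b), every cut of the resulting multigraph has at least $2k-2$ edges. For the correct guess, $A$ defines a cut with at most $3k-2\le2(2k-2)$ edges. All cuts within twice the minimum can be listed in polynomial time [12], and we test each of them. ∎
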